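\documentclass[11pt]{amsart}

\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\wh}{\widehat}

\begin{document}

\title{The complexity of tiles and spectral sets in low dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that deciding whether a finite set tiles $\Z^2$ by translation is equivalent to Boolean satisfiability under quasi-polynomial reductions. The problem remains hard for sets known to be spectral, and spectrality is just as hard to decide for sets known to tile. In the groups $\Z_n^3$ both problems are NP-complete, while in cyclic groups neither is, unless the polynomial hierarchy collapses.

The upper bound in the plane comes from a sharp form of Bhattacharya's periodicity theorem. A tile of $\Z^2$ of diameter $D$ has a tiling of period at most $\exp(C\log^2D/\log\log D)$, and this is best possible apart from the constant $C$.
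\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $E$ be a finite subset of a discrete Abelian group $G$. We call $E$ a {\em tile} if there is a set $T$, a {\em complement} of $E$, such that the translates $E+t$, $t\in T$, partition $G$. We call $E$ {\em spectral} if some set of characters of $G$, a {\em spectrum} of $E$, is an orthogonal basis of $\ell^2(E)$. The same words are used for sets of positive measure in $\R^d$, where null sets are ignored.

The {\em Spectral Set Conjecture} of Fuglede \cite{fug} predicted that the two properties coincide. Spectral sets which do not tile were found in dimension 5 by Tao \cite{tao}, in dimension 4 by Matolcsi \cite{mat} and in dimension 3 by Kolountzakis and Matolcsi \cite{km}. Tiles without spectra were found in \cite{km2,fmm}. Zhang \cite{zhang} recently disproved both directions in the plane.

One would still like to be able to recognize tiles and spectral sets. Kolountzakis and Matolcsi \cite[Section 4]{km} raised the question of whether this can be done efficiently in finite groups (see also \cite{km3}). They proved that a more general problem on difference sets is NP-complete, and left the two problems themselves open. In $\Z^2$ every tile has a periodic complement, by a theorem of Bhattacharya \cite{bha}, so tiling is decidable. For a tile $F$ of diameter $D$, Greenfeld and Tao \cite{gt1} bounded the period by $C(|F|)D^{O(|F|^4)}$. We know of no earlier hardness result in the plane. In $\Z^3$, recent preprints show that periodicity and decidability both fail \cite{oai,dl}.

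In this paper we show that both properties are hard to recognize from dimension 2 on, and that knowing one of them does not help with the other. Section \ref{sec:common} reduces questions about families of sets to questions about one set. In Section \ref{sec:two} we turn a graph on $m$ vertices, in time $m^{O(\log\log m)}$, into a planar spectral set which tiles if and only if the graph is 3-colourable. We also turn it into a planar tile which is spectral if and only if the graph is 3-colourable. In Section \ref{sec:three} a third coordinate makes the reduction polynomial, so that both problems are NP-complete in $\Z_n^3$.

In Section \ref{sec:period} we lower the exponent $O(|F|^4)$ of Greenfeld and Tao to a constant times the number of distinct prime factors of $|F|$, and we show that this is the correct order. This determines the complexity of tiling $\Z^2$ up to quasi-polynomial reductions. Finally, in Section \ref{sec:cyclic} we show that NP-completeness should not be expected in cyclic groups.

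Some of our tools are borrowed. Placing several sets in layers goes back to \cite{km2,fmm}, and the passage from finite groups to $\Z^d$ goes back to \cite{tao,mat,km2}. Reading tiling equations as conditions on the graph of a function is the method of \cite{gt2}. Our test sets are obtained by moving parts of a subgroup, as in Szab\'o \cite{szabo}. We claim no priority for the devices of giving each coordinate its own prime and of testing cycles of dependences; compare \cite{oai}.

\section{Common complements and common spectra}\label{sec:common}

We write $e(t)=e^{2\pi it}$ and $[n]=\{0,\dots,n-1\}$. The indicator function of a set $S$ is $\chi_S$, and $\wh S$ is the Fourier transform of $\chi_S$. In a finite group $G$, a set $T$ is a complement of $S$ if and only if $|S||T|=|G|$ and $\wh S\,\wh T$ vanishes off the origin. A set $\Lambda$ is a spectrum of $S$ if and only if $|\Lambda|=|S|$ and $\wh S$ vanishes at all non-zero differences of $\Lambda$. The latter says that the character matrix is a complex Hadamard matrix, so it is symmetric in $S$ and $\Lambda$. For sets lying in a subgroup, the existence of a common complement or spectrum does not depend on whether we work in the subgroup or in $G$.

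\begin{proposition}\label{stack}
Fix $d$. Let $S_1,\dots,S_k\subset\Z_N^d$ have the same size, and let $S_1$ be a subgroup. In time polynomial in $N$ and $k$ one can construct sets $E\subset\Z_n^d$ and $F\subset[D]^d$, with $n$ and $D$ polynomially bounded, such that the following are equivalent:
\begin{itemize}
\item[(i)] the sets $S_j$ have a common complement;
\item[(ii)] $E$ tiles $\Z_n^d$;
\item[(iii)] $F$ tiles $\Z^d$;
\item[(iv)] $F+[0,1)^d$ tiles $\R^d$.
\end{itemize}
Likewise, each of $E$, $F$ and $F+[0,1)^d$ is spectral if and only if the sets $S_j$ have a common spectrum.
\end{proposition}

\begin{proof}
Put $\sigma=|S_j|$. For $g\in\Z_N^d$ and a unit $u$ of $\Z_N$, the Fourier transforms of $u(S_j+g)$ and $S_j$ have the same zeros, by Galois conjugation. The sum of the former transforms over all $u$ is
$$
\tau_{j,g}(\gamma)=\mathrm{Tr}_{\Q(e(1/N))/\Q}\bigl(e(-\gamma\cdot g/N)\wh{S_j}(\gamma)\bigr)\in\Z .
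$$
If this vanishes for all $g$, then summing over $g\in-S_j$ gives $\mathrm{Tr}\,|\wh{S_j}(\gamma)|^2=0$, so $\wh{S_j}(\gamma)=0$.

We form the integer-valued function $W=\wh{S_1}+\sum_{j,g}\mu_{j,g}\tau_{j,g}$ one term at a time. At each step we choose $\mu_{j,g}\in\{N,2N,\dots,(N^d+1)N\}$ so that the new partial sum is non-zero wherever $\tau_{j,g}$ is non-zero. This is possible because each $\gamma$ excludes at most one value. In the end,
\begin{equation}\label{W}
|W(\gamma)|<1\quad\Longrightarrow\quad \wh{S_j}(\gamma)=0\ \text{ for all }j.
\end{equation}
By construction $W=\sum_{t\in\Z_\ell}\wh{A_t}$, where $\ell\equiv1\pmod N$ and each $A_t$ has the form $u(S_j+g)$. Put $n=N\ell$ and
$$
E=\bigcup_{t\in\Z_\ell}A_t\times\{t\}\subset\Z_N^d\times\Z_\ell\le\Z_n^d .
$$
Regard $E$ also as a subset of $[n]^d$, and put $K=7dn^d$ and $F=E+n[K]^d$.

If $T$ is a common complement, then $T\times\{0\}$ is a complement of $E$ in $\Z_N^d\times\Z_\ell$. Conversely, let $\nu$ be the projection to $\Z_N^d$, with multiplicities, of a complement of $E$ in this group. Then $W\wh\nu=0$ off the origin, so \eqref{W} gives $\chi_{S_j}*\nu=1$ for all $j$. Thus (i) and (ii) are equivalent.

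A complement $T\subset[n]^d$ of $E$ in $\Z_n^d$ gives the complement $T+Kn\Z^d$ of $F$. Conversely, let $T$ be a complement of $F$. It has density $1/(K^d|E|)$, and $(1-1/K)^dn^d/|E|>n^d/|E|-1$. As $n^d/|E|$ is an integer, some translate of $[(K-1)n]^d$ contains at least $n^d/|E|$ points of $T$. Suppose $t,t'$ are among them and $t+x-t'-x'=nz$, with $x,x'\in E$ and $z\in\Z^d$. Then $z\in[K]^d-[K]^d$, so $t+F$ meets $t'+F$, and $t=t'$. These points therefore form a complement of $E$ modulo $n$.

Clearly (iii) implies (iv). For the converse, restrict the tiling to a generic coset of $\Z^d$.

We turn to spectra. A common spectrum $\Lambda$ gives the spectrum $\Lambda\times\Z_\ell$ of $E$ in $\Z_N^d\times\Z_\ell$. A spectrum $\Lambda\subset[n]^d$ of $E$ in $\Z_n^d$ gives the spectrum $\frac1n(\Lambda+\frac1K[K]^d)$ of $F$.

Now let $\Lambda\subset[0,1)^d$ be a spectrum of $F$, so that $|\Lambda|=K^d\ell\sigma$. Write $n\lambda=\gamma_\lambda+\rho_\lambda$ with $\gamma_\lambda\in[n]^d$ and $\rho_\lambda\in[0,1)^d$. Classify $\lambda$ by the half-open grid cube of side $1/K$ containing $\rho_\lambda$, and by the restriction of the character $\gamma_\lambda$ to the factor $\Z_\ell$. Some class has at least $\sigma$ elements. For distinct $\lambda,\lambda'$ in this class the transform of $n[K]^d$ does not vanish at $\lambda-\lambda'$, so that of $E$ does. Hence
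$$
\Bigl|\sum_{x\in E}e\bigl(-(\gamma_\lambda-\gamma_{\lambda'})\cdot x/n\bigr)\Bigr|\le\frac{2\pi d|E|}{K}<1 .
$$
The sum is the value of $W$ at the restriction of $\gamma_\lambda-\gamma_{\lambda'}$ to $\Z_N^d$. By \eqref{W}, the restrictions of these characters $\gamma_\lambda$ form a common spectrum. Lastly, $F$ is spectral in $\Z^d$ if and only if $F+[0,1)^d$ is spectral in $\R^d$, by \cite[Theorem 4.2]{km2}.
\end{proof}

\section{Tiling and spectrality are hard in dimension 2}\label{sec:two}

For each fixed $d$ we consider two problems.

\begin{quote}
{\sc Problem TILE}$_d$ (resp.\ {\sc SPEC}$_d$):
\begin{itemize}
\item INPUT: An integer $n$ and a set $E\subset\Z_n^d$, given by the $n^d$ values of $\chi_E$.
\item OUTPUT: YES if $E$ is a tile (resp.\ is spectral), and NO otherwise.
\end{itemize}
\end{quote}

A set $F\subset[D]^d\subset\Z^d$ is given in the same way, by $D^d$ bits. {\em Quasi-polynomial} time means time $\exp((\log L)^{O(1)})$ on inputs of length $L$. Recall that deciding whether a graph is 3-colourable is NP-complete \cite{gj}.

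\begin{theorem}\label{two}
Given a graph $\Gamma$ on $m\ge3$ vertices, one can construct in time $m^{O(\log\log m)}$ two sets $E$ and $E'$, each in a group of the form $\Z_n^2$, such that
\begin{itemize}
\item[(a)] $E$ is spectral, and $E$ tiles if and only if $\Gamma$ is 3-colourable;
\item[(b)] $E'$ tiles, and $E'$ is spectral if and only if $\Gamma$ is 3-colourable.
\end{itemize}
The same holds for finite subsets of $\Z^2$, and for finite unions of unit squares in $\R^2$.
\end{theorem}

In particular, a polynomial algorithm for any of these problems would solve every problem of NP in time $L^{O(\log\log L)}$.

We first describe the sets which will serve as tests. Let $N$ be odd and square-free. Write the elements of $\Z_N^2$ as $(x,y)$, with components $x_p,y_p\in\Z_p$ for the primes $p\mid N$. We identify $\Z_N^2$ with its dual by the pairing
$$
\langle(x,y),(x',y')\rangle=\prod_{p\mid N}e\bigl((x_py'_p-x'_py_p)/p\bigr).
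$$
Let $\delta(0)=1$ and $\delta(t)=0$ for $t\ne0$. There are three kinds of test sets, each of size $N$.

\smallskip
{\em Subgroups.} For $c\in\Z_p\cup\{\infty\}$ let $L_p(c)\le\Z_p^2$ be the line of slope $c$; thus $L_p(\infty)=\{0\}\times\Z_p$. A subgroup test is a product $\prod_pL_p(c_p)$. Slopes which are not specified are $\infty$.

{\em Dependence tests.} For distinct primes $p,q\mid N$ let
$$
J_{p,q}=\{(x,y):\ x_q=\delta(y_p),\ \text{all other components of $x$ are }0\}.
$$

{\em Clause tests.} Take distinct primes $p_1,\dots,p_k\mid N$ with $k\ge2$, and values $b_i\in\Z_{p_i}$. Reading indices modulo $k$, let
$$
C=\Bigl\{\bigl(\delta(u_{i-1}),\,u_i+b_i\delta(u_{i-1})\bigr)_{i=1}^k:\ u_i\in\Z_{p_i}\Bigr\}\subset\prod_i\Z_{p_i}^2 .
$$
The clause test is the product of $C$ with the lines $L_p(\infty)$ at the remaining primes.

\begin{proposition}\label{tests}
A set $T\subset\Z_N^2$ is a complement of a subgroup test if and only if it is a spectrum of it. When all slopes are $\infty$, this means that $T$ is the graph of a map $f=(f_p):\Z_N\to\Z_N$. For such a graph the following hold.
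\begin{itemize}
\item[(a)] $T$ is a complement of $J_{p,q}$ if and only if $f_p$ does not depend on $x_q$. It is a spectrum of $J_{p,q}$ if and only if $f_q$ does not depend on $x_p$.
\item[(b)] Suppose that $f_{p_i}(x)=\theta_ix_{p_i}+\beta_i$ for $1\le i\le k$, where $\theta_i$ and $\beta_i$ are functions of the components of $x$ other than $x_{p_1},\dots,x_{p_k}$. Then $T$ is a complement of the clause test if and only if at every $x$ we have $\theta_i=b_i$ for some $i$. The same condition is necessary and sufficient for $T$ to be a spectrum of the clause test.
\end{itemize}
\end{proposition}

\begin{proof}
A product of lines is its own annihilator. Its complements and its spectra are therefore both the sets which meet each of its cosets once.

(a) Let $e_q\in\Z_N$ have $q$-component 1 and all other components 0. Up to sign, the differences of $J_{p,q}$ with non-zero first coordinate are exactly the vectors $(e_q,w)$ with $w_p\ne0$. The set $T-T$ avoids them if and only if $f_p(x+e_q)=f_p(x)$ for all $x$. This proves the first claim.

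The characters given by $J_{p,q}$, restricted to $T$, are the functions
$$
x\mapsto e\bigl(\delta(y_p)f_q(x)/q\bigr)\prod_{l\mid N}e(-y_lx_l/l),\qquad y\in\Z_N,
$$
where $l$ runs over primes. Two of them with the same value of $\delta(y_p)$ are orthogonal. The remaining pairs are all orthogonal if and only if the Fourier transform of $e(f_q/q)$ vanishes at every frequency with non-zero $p$-component. This says that $f_q$ does not depend on $x_p$.

(b) Fix the components of $x$ at the primes outside the clause, and project the corresponding part of $T$ to $\prod_i\Z_{p_i}^2$. We get a coset of $\prod_iL_{p_i}(\theta_i)$. Since the other factors of the test are vertical lines, $T$ is a complement (resp.\ a spectrum) of the test if and only if each such coset is a complement (resp.\ a spectrum) of $C$. In both cases this means that $C$ meets each coset of $\prod_iL_{p_i}(\theta_i)$ once. Equivalently, the map
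$$
(u_i)_i\mapsto\bigl(u_i+(b_i-\theta_i)\delta(u_{i-1})\bigr)_i
$$
is injective. If $\theta_j=b_j$, we recover $u_j$ from the image, then $u_{j+1}$, and so on around the cycle. If $\theta_i\ne b_i$ for all $i$, then $0$ and $(b_i-\theta_i)_i$ have the same image.
\end{proof}

The two properties thus differ only in the direction in which they read a dependence test.

\begin{proof}[Proof of Theorem \ref{two}]
Let the vertex set of $\Gamma$ be $\Z_m$. A {\em token} is a vertex together with a colour $0$, $1$ or $2$. Two tokens {\em conflict} if their vertices are adjacent and their colours agree. Code the tokens by distinct words of $\kappa=\lceil\log_2 3m\rceil$ bits.

Call the first $2\kappa+4$ odd primes {\em variable primes}. Among them $3,5,7,11$ are {\em link} primes, $\kappa$ others are {\em left} primes, and the last $\kappa$ are {\em right} primes. Let $r,s$ be the two smallest primes exceeding $77m$ and all the variable primes. Let $N$ be the product of $r$, $s$ and the variable primes. Then $N=m^{O(\log\log m)}$.

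An assignment of bits $\theta_p$ to the variable primes is {\em legal} if the left bits code a token $a$, the right bits code a token $b$, and
\begin{itemize}
\item[(R1)] $a$ and $b$ do not conflict;
\item[(R2)] $\theta_3\ne\theta_5$ and $\theta_7\ne\theta_{11}$;
\item[(R3)] if $\theta_3=0$ then $a=b$;
\item[(R4)] if $\theta_7=0$ then the vertex of $a$ is the vertex of $b$ plus 1.
\end{itemize}
Let $\mathcal S$ be the following family of tests.
\begin{itemize}
\item[(S0)] The subgroup with all slopes $\infty$.
\item[(S1)] For each variable prime $p$ and each $c\in\Z_p\setminus\{0,1\}$, the subgroup with slope $c$ at $p$.
\item[(S2)] The sets $J_{p,q}$ for all distinct variable primes $p,q$, the sets $J_{p,s}$ for left primes $p$, and the sets $J_{p,r}$ for right primes $p$.
\item[(S3)] For each illegal assignment $(\varepsilon_p)$, the clause test on all the variable primes with values $b_p=1-\varepsilon_p$.
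\item[(S4)] The subgroup with slope 0 at $3,5,s$, and the subgroup with slope 0 at $7,11,r$.
\end{itemize}
The number of tests is polynomial in $m$.

\smallskip
{\em A common complement gives a colouring.} By (S0) it is the graph of a map $f$. Let $p$ be a variable prime, and fix all components of $x$ except $x_p$. By (S1) the graph of $x_p\mapsto f_p$ determines no slopes other than 0 and 1. It is a line, since three non-collinear points determine three slopes. By (S2),
\begin{equation}\label{affine}
f_p(x)=\theta_p(x_r,x_s)\,x_p+\beta_p(x_r,x_s),\qquad\theta_p\in\{0,1\},
\end{equation}
where the left bits depend only on $x_r$ and the right bits only on $x_s$. By (S3) the assignment $(\theta_p)$ is legal at every $(x_r,x_s)$. In particular, we obtain tokens $a(x_r)$ and $b(x_s)$.

Fix $x_r$ and all other components except $x_3,x_5,x_s$. By (S4) the map $(x_3,x_5,x_s)\mapsto(f_3,f_5,f_s)$ is a bijection, so $f_5$ takes each value $3s$ times. If $\theta_5$ were 0 for all $x_s$, each of these counts would be a multiple of 5. Hence for every $x_r$ there is an $x_s$ with $\theta_5=1$, that is, with $\theta_3=0$. In the same way, for every $x_s$ there is an $x_r$ with $\theta_7=0$.

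By (R3), every value of $a$ is therefore a value of $b$. By (R4), the set of vertices occurring in the values of $a$ is closed under adding 1, so it is all of $\Z_m$. By (R1), no two values of $a$ conflict. Choosing one such token at each vertex gives a 3-colouring.

\smallskip
{\em A colouring gives a common complement.} Choose maps $i:\Z_r\to\Z_m$ and $j:\Z_s\to\Z_m$ whose fibres all have at least 77 elements. For each $x_r$ choose a set $Y\subset j^{-1}(i(x_r))$ with $|Y|\equiv0\pmod3$ and $|Y|\equiv s\pmod5$. Split $Y$ into blocks of size 3, and $\Z_s\setminus Y$ into blocks of size 5. Label the elements of each block of size $p$ by $\Z_p$.

Suppose that $x_s$ has label $t$ in a block of size $p$, and let $\{p,p'\}=\{3,5\}$. Put $f_p=t$ and $f_{p'}=x_{p'}$, and let $f_s$ be the element with label $x_p$ in the same block. For fixed $x_r$, the map $(x_3,x_5,x_s)\mapsto(f_3,f_5,f_s)$ is an involution, so the first test in (S4) is passed. Also $f_3,f_5$ have the form \eqref{affine}, with $\theta_3\ne\theta_5$, and $\theta_3=0$ only if $i(x_r)=j(x_s)$.

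Define $f_7,f_{11},f_r$ in the same way. Here, for each $x_s$, we split $\Z_r$ into blocks of sizes 7 and 11, with the blocks of size 7 inside $i^{-1}(j(x_s)+1)$. The second test in (S4) is then passed, $\theta_7\ne\theta_{11}$, and $\theta_7=0$ only if $i(x_r)=j(x_s)+1$.

So far we have not used the colouring. Let $a$ and $b$ be the vertices $i(x_r)$ and $j(x_s)$ with their colours. For left and right primes put $f_p=\theta_px_p$, where the $\theta_p$ are the bits coding $a$ and $b$. The assignment is everywhere legal, and Proposition \ref{tests} shows that the graph of $f$ is a complement of every member of $\mathcal S$.

\smallskip
{\em A common spectrum always exists.} Keep $f_3,f_5,f_7,f_{11},f_r,f_s$ as above. Let $a$ be the vertex $i(x_r)$ with colour 0. Let $b$ be the vertex $j(x_s)$, with colour 0 if $j(x_s)=i(x_r)$ and colour 1 otherwise. Define $f_p=\theta_px_p$ for left and right primes as before. The assignment is again legal everywhere, whatever the graph is.

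The token $b$ now depends on $x_r$, but this is allowed. For a spectrum, (S2) only asks that $f_q$ be independent of $x_p$ for distinct variable primes $p,q$, that $f_s$ be independent of the left components of $x$, and that $f_r$ be independent of the right components. All this holds, so the graph of $f$ is a common spectrum.

\smallskip
Proposition \ref{stack} applied to $\mathcal S$ now gives (a) in all three settings. For (b), replace each $J_{p,q}$ by $J_{q,p}$. By Proposition \ref{tests}, the three arguments above then hold with the words complement and spectrum interchanged.
\end{proof}

\section{Both problems are NP-complete in dimension 3}\label{sec:three}

The factor $\log\log m$ above comes from spending a prime on every bit. With one more coordinate, a single large prime can hold both tokens.

\begin{theorem}\label{three}
For every fixed $d\ge3$ the problems {\sc TILE}$_d$ and {\sc SPEC}$_d$ are NP-complete. It is also NP-hard to decide whether a finite subset of $\Z^3$, or a finite union of unit cubes in $\R^3$, is spectral.
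\end{theorem}

\begin{proof}
A complement or a spectrum in $\Z_n^d$ can be checked in polynomial time, the latter by division by cyclotomic polynomials. For hardness it is enough to take $d=3$. We modify the proof of Theorem \ref{two}.

Code the token with vertex $i\in[m]$ and colour $c$ by the integer $5i+c$. The conclusion of (R4) becomes $a-b\in\Delta$, where
$$
\Delta=\{3,\dots,7\}\cup\{3-5m,\dots,7-5m\}.
$$
Discard the left and right primes, and add ten fixed link primes $p_t$, $t\in\Delta$. Choose $r,s$ as before, and take one further prime $P>25m^2$ with $P=O(m^2)$. The product $N$ of all these primes is $O(m^4)$.

Let $G=\Z_N^2\times\Z_P$. For $(\alpha,\beta)\in\Z_P^2\setminus\{0\}$ let $\pi_{\alpha,\beta}:G\to\Z_N^2$ be the surjective homomorphism which sends $(x,y,z)$ to $(x,y)$ with $y_P$ replaced by $\alpha y_P+\beta z$. Let $\pi$ be one of these maps, and let $S$ be a test. A set $T\subset G$ is a complement of $\pi^{-1}(S)$ if and only if $\pi$ maps it injectively onto a complement of $S$. It is a spectrum of $\{\langle w,\pi(\cdot)\rangle:w\in S\}\subset\wh G$ if and only if $\pi$ maps it injectively onto a spectrum of $S$. In either problem we may therefore impose tests on each of the sets $\pi_{\alpha,\beta}(T)$. For spectra we reverse the dependence tests, as before.

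On $\pi_{1,0}(T)$ impose (S0) and (S4), together with (S1) and (S2) for the link primes. Then $T$ is the graph of a map $(f,g):\Z_N\to\Z_N\times\Z_P$, and \eqref{affine} holds at the link primes.

On $\pi_{1,0}(T)$ and $\pi_{0,1}(T)$ use dependence tests to make $f_P$ a function of $x_P,x_r$ and $g$ a function of $x_P,x_s$. On the same two sets, use subgroup tests to forbid all slopes at $P$ other than the $3m$ tokens. By the theorem of R\'edei and Megyesi \cite{redei}, any $P$ non-collinear points of $\Z_P^2$ determine at least $(P+3)/2$ directions. Hence $f_P$ and $g$ are affine in $x_P$, and their slopes are tokens $a(x_r)$ and $b(x_s)$.

The slope of $\pi_{1,5m}(T)$ at $P$ is $a+5mb$, which determines both tokens. Subgroup tests forbidding the slopes of conflicting pairs therefore express (R1).

The slope of $\pi_{1,-1}(T)$ at $P$ is $a-b$. On this set impose four clause tests expressing (R2), and clause tests for
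\begin{gather*}
(\theta_3=1\text{ or }a-b=0),\qquad(\theta_7=1\text{ or }\theta_{p_t}=0\text{ for some }t\in\Delta),\\
(\theta_{p_t}=1\text{ or }a-b=t)\quad\text{for each }t\in\Delta.
\end{gather*}
These imply (R3) and (R4). As before, a set $T$ passing all the tests yields a 3-colouring.

Conversely, given a colouring, define $a$, $b$ and $f_3,f_5,f_7,f_{11},f_r,f_s$ as before. Put $f_P=ax_P$ and $g=bx_P$. Put $f_{p_t}=0$ if $a-b=t$, and $f_{p_t}=x_{p_t}$ otherwise. The resulting graph passes all the tests. Since $G$ and $\wh G$ embed in $\Z_N^3$, Proposition \ref{stack} completes the proof.
\end{proof}

\section{Periods of planar tilings}\label{sec:period}

We say that $T\subset\Z^2$ has {\em period} $M$ if it is invariant under $M\Z^2$. Let $\omega(n)$ be the number of distinct prime factors of $n$.

\begin{theorem}\label{upper}
If $F\subset[D]^2$ tiles $\Z^2$, then it has a complement with period
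$$
M\le|F|^5(2D^2)^{5\omega(|F|)}.
$$
In particular, $\log M=O(\log^2D/\log\log D)$.
\end{theorem}

\begin{proof}
Translate $F$ so that $0\in F$. By \cite{bha} there is a complement $T$ with some period $M$, and then $|F|$ divides $M^2$. We use the dilation lemma \cite{tij,gt1}: if $u\ge1$ is coprime to $|F|$, then $T$ is also a complement of $uF$.

If a prime $p$ divides $M$ but not $|F|$, it follows that $\frac1p(T\cap p\Z^2)$ is a complement of $F$ with period $M/p$. So we may assume that $M$ and $|F|$ have the same prime factors. Let $p$ be one of them, and write $M=p^aM'$ with $p\nmid M'$. Let $q=q_p$ be the least power of $p$ with $q\ge2D^2$. We show that if $p^a>q^5$ then $F$ has a complement with period $L=q^5M'$. Treating the primes in turn then gives the period $\prod_{p\mid|F|}q_p^5$, and this proves the theorem because $q_p<2pD^2$.

\smallskip
{\em Decomposition.} This step follows \cite{gt1}, for one prime at a time. Average the identity $\sum_{f\in F}\chi_T(x-uf)=1$ over $u=1+tpM'$, $t\in[p^a]$. The term belonging to $f\ne0$ becomes invariant under $pM'f$. Write $f=gh$ with $h$ primitive and $|g|<D$. The term is also invariant under $Mh$, and hence under $qM'h$. Collecting parallel vectors, we get
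\begin{equation}\label{dec}
\chi_T+\varphi_1+\dots+\varphi_k=1,\qquad k<D^2.
\end{equation}
Here $\varphi_j\ge0$ has period $M$, takes values in $p^{-a}\Z$, and is invariant under $qM'h_j$. The vectors $h_j$ are primitive and pairwise independent, with coordinates less than $D$ in absolute value. For $i\ne j$ we have $0<|\det(h_i,h_j)|<q$, so
\begin{equation}\label{span}
q\Z^2\subset\Z h_i+\Z h_j+p^a\Z^2 .
\end{equation}
Put $H=q^2M'\Z^2$. By \eqref{span}, each $w\in H$ is congruent modulo $M$ to the sum of a multiple of $qM'h_i$ and a multiple of $qM'h_j$. This has two consequences.

First, if $x-x'\in H$, there is a point $z$ with $\varphi_i(z)=\varphi_i(x)$ and $\varphi_j(z)=\varphi_j(x')$. Thus
\begin{equation}\label{sup}
\varphi_i(x)+\varphi_j(x')\le1\qquad(i\ne j,\ x-x'\in H).
\end{equation}
Second, fix $j$ and $w\in H$, and let $X_w$ denote translation by $w$. For each $i\ne j$ let $w_i$ be the multiple of $qM'h_i$ in the above splitting of $w$. The operator $\prod_{i\ne j}(X_{w_i}-1)$ kills every $\varphi_i$ with $i\ne j$, and acts on $\varphi_j$ as $(X_w-1)^{k-1}$. Applying it to \eqref{dec} and using $k<q$, we get
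\begin{equation}\label{poly}
(X_w-1)^q\varphi_j\equiv0\pmod1 .
\end{equation}

\smallskip
{\em The structure on a coset.} We claim that for each coset $B$ of $H$ the set $T\cap B$ either is invariant under one of the vectors $q^2M'h_j$, or has period $L$.

Suppose that some $\varphi_j$ is at least $1-1/q$ at a point of $B$. By \eqref{sup}, $\sum_{i\ne j}\varphi_i<1$ throughout $B$. Then \eqref{dec} shows that $T\cap B$ is the zero set of $\varphi_j$ in $B$, which is invariant under $q^2M'h_j$.

Suppose instead that $\varphi_j<1-1/q$ on $B$ for all $j$. Fix $j$ and $w\in H$, put $X=X_w$, and let $\psi:B\to p^{-a}\Z/\Z$ be $\varphi_j$ modulo 1. It is enough to show that $X^{q^3}\psi=\psi$, since $\psi$ determines $\varphi_j$ on $B$.

We work in the finite $p$-group $R=\Z[X]\psi$. Below, $Q_0,Q_1,Q_2$ denote elements of $\Z[X]$. By \eqref{poly} we have $X^q=1+pQ_0$ on $R$, so $Y=X^{q^2}$ is congruent to 1 modulo $pq$. Let $t$ be the least power of $p$ with $Y^t\psi=\psi$, and suppose that $t>q$. Put $U=Y^{t/q}=1+pqQ_1$ and $\eta=(U-1)\psi$. Then
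$$
0=(U^q-1)\psi=(1+U+\dots+U^{q-1})\eta=q(1+pQ_2)\eta .
$$
As $1+pQ_2$ is invertible on $R$, we get $q\eta=0$. Hence $U\eta=\eta$, and $U^i\psi=\psi+i\eta$ for all $i$. The minimality of $t$ gives $(q/p)\eta\ne0$, so some value of $\eta$ has order exactly $q$. Thus $\psi$ takes all values in a coset of $q^{-1}\Z/\Z$. One of them has fractional part at least $1-1/q$, a contradiction. So $t\le q$, and the claim is proved.

\smallskip
{\em Shortening the period.} By the claim, $T$ is a disjoint union of sets $T_0,T_1,\dots,T_k$ of period $M$, where $T_0$ has period $L$ and $T_j$ is invariant under $q^2M'h_j$ for $j\ge1$. Expand their indicator functions in characters $e(\xi\cdot x)$, $\xi\in(M^{-1}\Z/\Z)^2$, and call $\xi$ {\em high} if $L\xi\ne0$. No high frequency occurs in $T_0$. By \eqref{span}, none occurs in two different sets $T_i,T_j$. Since $\chi_F*\chi_T=1$, we have $\wh F(\xi)=0$ at every high frequency of every $T_j$.

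Fix $j\ge1$, complete $h_j$ to a basis $h_j,h'$ of $\Z^2$, and call the cosets of $\Z h_j$ {\em rows}. The set $F$ lies in at most $2(D-1)^2+1\le q$ consecutive rows. For a high frequency $\xi$ of $T_j$ put $\alpha=e(-\xi\cdot h_j)$ and $\beta=e(-\xi\cdot h')$. Then
$$
0=\wh F(\xi)=\sum_iF_i(\alpha)\beta^i ,
$$
where the integer Laurent polynomial $F_i$ describes the $i$-th row of $F$. The order of $\alpha$ divides $q^2M'$, while the order of $\beta$ is divisible by $pq^5$. So $\beta$ has degree greater than $q^3$ over $\Q(\alpha)$, and therefore $F_i(\alpha)=0$ for all $i$.

It follows that convolution with $\chi_F$ kills the restriction of $e(\xi\cdot x)$ to any single row. The function $\chi_{T_j}(x+Lh')-\chi_{T_j}(x)$ has only high frequencies, so its restriction to any row is killed as well. Hence $\chi_F*\chi_{T_j}$ does not change if we replace the contents of a row of $T_j$ by those of another row, moved by a multiple of $Lh'$. As $F$ is finite, we may do this in all rows at once.

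Let $T_j'$ be obtained by repeating $L$ consecutive rows of $T_j$ in this way. It has period $L$, and $\chi_F*(\chi_{T_0}+\sum_j\chi_{T'_j})=1$. The function in parentheses is non-negative and integer-valued, so it is the indicator function of a complement with period $L$.
\end{proof}

Next, we show that the bound has the right order. In particular, no bound polynomial in $D$ is possible.

\begin{theorem}\label{lower}
There is $c>0$ such that for every large $D$ some tile $F\subset[D]^2$ has no complement with period less than $\exp(c\log^2D/\log\log D)$.
\end{theorem}

\begin{proof}
Let $N=p_1\cdots p_k$ be the product of the first $k$ primes, with $k$ large. Let $h_i$ be the largest power of $p_i$ not exceeding $N$. Put
$$
S_0=\{0\}\times[N],\qquad S_i=h_i[p_i]\times p_i[N/p_i]\quad(1\le i\le k).
$$
The complements of $S_0$ are the sets $\{(x,y):y\equiv f(x)\bmod N\}$. Such a set is a complement of $S_i$ if and only if, for every $x$, the numbers $f(x-jh_i)$, $j\in[p_i]$, are distinct modulo $p_i$. The congruences $f(x)\equiv\lfloor x/h_i\rfloor\pmod{p_i}$ therefore define a common complement. For any common complement, $f$ modulo $p_i$ has period $p_ih_i$ but not $h_i$. So every period of $f$ is a multiple of $\prod_ip_ih_i>N^k$.

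To combine these sets take a prime $\ell$ with $N<\ell<2N$, and put
$$
F=\{(\ell x+t,y):\ t\in[\ell],\ (x,y)\in A_t\}\subset[2N^3]^2 .
$$
Here $A_t=S_{t+1}$ for $t<k$. For $t\ge k$ we take $A_t=S_0+(i_t,Nj_t)$, with $i_t,j_t\in\{0,1,2\}$ chosen uniformly and independently at random.

Let $|x|<2\ell$, $\ell\nmid x$ and $|j|\le1$. There are at least $(\ell-1)/2-k$ disjoint pairs $t,t'\ge k$ with $t-t'\equiv x\pmod\ell$. Each of them satisfies $t-t'+\ell(i_t-i_{t'})=x$ and $j_t-j_{t'}=j$ with probability at least $1/81$. There are fewer than $12\ell$ choices of $(x,j)$. So for large $k$ we can arrange that
\begin{equation}\label{diff}
(x,y)\in F-F\quad\text{whenever }|x|<2\ell,\ \ell\nmid x,\ |y|<2N .
\end{equation}

Stretching a common complement of the $S_i$ horizontally by $\ell$ gives a complement of $F$. Conversely, let $T$ be a complement of $F$ with period $M$. Consider a window of $2\ell$ columns and $2N$ rows. By \eqref{diff}, the points of $T$ in it have first coordinates congruent modulo $\ell$, so they lie in at most two columns. Each column of the window holds at most two of them, because $F$ contains a translate of $S_0$.

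On average a window holds $4\ell N/|F|=4$ points of $T$. By periodicity, every window holds exactly four. Two windows one step apart then share a point of $T$, so all first coordinates in $T$ are congruent modulo $\ell$. Hence $T$ is a translate of a stretched common complement of the $S_i$, and $M>N^k$.

Given $D$, take the largest $k$ with $2N^3\le D$. Chebyshev's estimates give $k\log N\ge c\log^2D/\log\log D$.
\end{proof}

Finally, we state the consequence for the decision problem.

\begin{theorem}\label{complete}
Deciding whether a finite set tiles $\Z^2$ and deciding whether a Boolean formula is satisfiable are reducible to each other in quasi-polynomial time.
\end{theorem}

\begin{proof}
One direction follows from Theorem \ref{two}. For the other, let $M=\prod_{p\mid|F|}q_p^5$ be as in the proof of Theorem \ref{upper}. Then $F$ tiles if and only if the equations $\sum_{f\in F}t(x-f)=1$, $x\in\Z_M^2$, have a solution $t:\Z_M^2\to\{0,1\}$. This can be written as a Boolean formula of quasi-polynomial length.
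\end{proof}

\section{Algorithmic questions in cyclic groups}\label{sec:cyclic}

In $\Z_n$ the zeros of $\wh E$ carry too little information for a polynomial reduction from satisfiability. The counting argument below is that of Fortnow and Santhanam \cite{fs}.

\begin{theorem}\label{cyclic}
If {\sc TILE}$_1$ or {\sc SPEC}$_1$ is NP-hard under polynomial-time many-one reductions, then $\mathrm{coNP}\subset\mathrm{NP/poly}$, and so the polynomial hierarchy collapses.
\end{theorem}

\begin{proof}
Whether $\wh E(\gamma)=0$ depends only on the order of $\gamma$. Define the {\em signature} of $E\subset\Z_n$ to consist of $n$, $|E|$, and the set of orders at which $\wh E$ vanishes. By the criteria at the start of Section \ref{sec:common}, the signature determines the answer to both problems. By the divisor bound, it can be written with $n^{o(1)}$ bits.

Suppose there is a reduction from satisfiability. Given $m$ formulas of $m$ bits each, apply it to their disjunction and take the signature. For large $m$ at most $2^m$ signatures arise.

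Let $X$ be a non-empty set of unsatisfiable formulas of $m$ bits. Some signature is shared by at least $(|X|/2)^m$ tuples in $X^m$, so at least half of the members of $X$ occur in these tuples. Start with all unsatisfiable formulas of $m$ bits, record such a signature, remove the formulas which occur, and repeat. We obtain a list of at most $m+1$ signatures, each with answer NO. A formula of $m$ bits is unsatisfiable if and only if it occurs in an $m$-tuple whose signature is on the list. With the list as advice, this is an NP condition.
\end{proof}

Two questions are not settled here. First, Theorem \ref{cyclic} does not provide an algorithm. For {\sc TILE}$_1$ a polynomial one follows from the Coven--Meyerowitz conditions \cite{cm}, whose necessity has recently been announced \cite{pra}, but we know of none for {\sc SPEC}$_1$. Second, we do not know whether the factor $\log\log m$ can be removed from Theorem \ref{two}, which would make {\sc TILE}$_2$ and {\sc SPEC}$_2$ NP-complete in the strict sense.

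\end{document}
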